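\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathbb N}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\vp}{\operatorname{vp}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\ii}{\mathrm i}

\begin{document}
\title[Foulkes' conjecture in fixed dimension]{Plethysm coefficients beyond stability:\\ Foulkes' conjecture in fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every finite-dimensional complex vector space $V$, the $\GL(V)$-module $\Sym^a(\Sym^bV)$ embeds in $\Sym^b(\Sym^aV)$ for all but finitely many pairs $a\le b$. The proof combines exact inequalities between spaces of semi-invariants with a local limit theorem for plethysm coefficients which is valid up to the walls of the Weyl chamber.
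\end{abstract}
\maketitle

\section*{Introduction}

The decomposition of $\Sym^n(\Sym^dV)$ into irreducible $\GL(V)$-modules is a central open problem of algebraic combinatorics \cite{Stanley}. For a partition $\lambda$, set $\lambda_{[nd]}=(nd-|\lambda|,\lambda_1,\lambda_2,\dots)$. We write $p_\lambda(n,d)$ for the multiplicity in $\Sym^n(\Sym^dV)$ of the irreducible module labelled by $\lambda_{[nd]}$, and take it to be zero if $\lambda_{[nd]}$ is not a partition. This is the plethysm coefficient denoted $p((n),(d),\lambda_{[nd]})$ in \cite{BP}. In 1950 Foulkes \cite{Foulkes} conjectured that
\begin{equation}\tag{1}\label{F}
p_\lambda(a,b)\le p_\lambda(b,a)\qquad\text{for all $a\le b$ and all $\lambda$.}
\end{equation}

The known cases are of three kinds. First, \eqref{F} holds for $a\le6$ \cite{Thrall,DS,MN,McKay,CIM,O1}. Second, it holds when $b$ is large compared with $a$. This is due to Brion \cite{Brion93}, who later gave a bound depending on $\dim V$ \cite{Brion97}; the recent preprint \cite{O2} shows that $b\ge a(a-1)$ suffices. Third, it holds for special shapes. For $\dim V=2$ it is Hermite reciprocity \cite{Hermite}, and for $|\lambda|\le a$ both sides take the same stable value, by Manivel \cite{Manivel} and Bowman--Paget \cite{BP} (see also \cite{Sarkar}). Bowman and Paget conclude that each fixed $\lambda$ satisfies \eqref{F} once $a$ is large. To our knowledge, the case $\dim V=3$, $b=a+1$ has remained open for every $a\ge7$.

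Our main theorem bounds only the number of rows of $\lambda$. There is no restriction on its size, and none on the distance between $a$ and $b$.

\begin{thmA}
For every $r$ there is an $a_0(r)$ such that \eqref{F} holds for all $b\ge a\ge a_0(r)$ and all $\lambda$ with at most $r$ parts. Consequently, for every finite-dimensional complex vector space $V$, there is a $\GL(V)$-equivariant injection
$$\Sym^a(\Sym^bV)\hookrightarrow\Sym^b(\Sym^aV)$$
for all but finitely many pairs $a\le b$.
\end{thmA}

The proof also shows how far Hermite reciprocity persists outside the stable range.

\begin{thmB}
One can choose $a_0(r)$ so that the following holds. Let $a_0(r)\le a<b\le a^2$, let $\lambda$ have at most $r$ parts, and suppose that $\lambda_1\ge2a$ and that $\lambda_{[ab]}$ is a partition. Then equality holds in \eqref{F} if and only if $\lambda_2\le1$.
\end{thmB}

Most earlier work studies the Foulkes--Howe map, which can fail to have maximal rank \cite{MN}. We compare the multiplicities directly. When $\lambda_1$ is much smaller than $a^2$, both may be extremely close to the stable value, and we match their deviations from it by an algebraic construction. When $\lambda_1$ is larger, we compare the two characters near a saddle point.

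Several ideas are borrowed. Lemma~\ref{sl2} is the step behind McKay's propagation theorem \cite{McKay,Ikenmeyer}. The conditioning of independent random variables follows Fristedt \cite{Fristedt}; Melczer, Panova and Pemantle \cite{MPP} used it for binary forms. Our treatment of the Weyl denominator is modelled on the asymptotics of tensor powers \cite{Biane,TZ}. The use of the Schwarzian derivative comes from interval dynamics \cite{Singer}.

\subsection*{What remains open}
The full conjecture requires $r=a-1$, and we do not prove it. We argue by compactness and obtain no value for $a_0(r)$. We use \cite{O2} only to discard the pairs with $b>a^2$; any polynomial bound in fixed dimension would serve.

\subsection*{An example}
Evaluate both characters at $\operatorname{diag}(1,q,w)$ and put $[m]=1+q+\dots+q^{m-1}$. The computation in Lemma~\ref{analytic} gives
$$h_b[h_a]-h_a[h_b]=\binom{a+b}{a}_{\!q}\frac{q^a[b-a][a-1][b-1]}{[a+b][a+b-1]}\,w^2+O(w^3).$$
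For $(a,b)=(2,3)$ the leading term is $q^2w^2$, the character labelled by $(2,2,2)$. For $b=a+1$ and $q=1$, the two coefficients of $w^2$ differ by a proportion of only about $2/a^2$. So first-order asymptotics for the two sides of \eqref{F} would not be enough.

\subsection*{The structure of the paper}
Section~\ref{s1} sets up the characters and Section~\ref{s2} proves the exact inequalities. Sections~\ref{s3} and~\ref{s4} establish the local limit theorem. Sections~\ref{s5} and~\ref{s6} treat small and large $\lambda_1$ respectively. Theorems A and B are deduced in Section~\ref{s7}.

\section{Plethysm coefficients and vector partitions}\label{s1}

Fix $r\ge1$. Let $V$ have basis $v_0,\dots,v_r$, and let $W$ be the span of $v_1,\dots,v_r$. We write $x=(x_1,\dots,x_r)$, $x_0=1$ and $x_j=e^{-\theta_j}$, and we call $x$ \emph{ordered} if $1\ge x_1\ge\dots\ge x_r>0$. The notation $A\ll B$ means $A=O(B)$. An unadorned $h_d$ stands for $h_d(1,x)$.

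The character $Z_{n,d}(x)=h_n[h_d]$ of $\Sym^n(\Sym^dV)$ counts multisets of $n$ vectors $\alpha\in\NN^r$ with $|\alpha|\le d$, each vector having weight $x^\alpha$. It increases coefficientwise with $n$ and $d$ to
$$Z_\infty(x)=\prod_{\alpha\ne0}(1-x^\alpha)^{-1}=\sum_\nu\vp(\nu)x^\nu,$$
where $\vp(\nu)$ is the number of vector partitions of $\nu$. Let $\langle H\rangle_\lambda$ be the coefficient of $x^\lambda$ in $H\prod_{0\le i<j\le r}(1-x_j/x_i)$. By Weyl's formula, $p_\lambda(n,d)=\langle Z_{n,d}\rangle_\lambda$ whenever $\lambda_{[nd]}$ is a partition. The stable value is $\overline p_\lambda=\langle Z_\infty\rangle_\lambda$, and it is attained for $n,d\ge|\lambda|$ \cite[Theorem A]{BP}. If $H$ has non-negative coefficients and $x$ is ordered, then Cauchy's estimate gives
\begin{equation}\label{crude}
|\langle H\rangle_\lambda|\ll H(x)x^{-\lambda}.
\end{equation}
For given $n$ and $d$ we put
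$$\zeta_{n,d}=\frac{Z_{n-1,d}}{Z_{n,d}},\qquad \xi_{n,d}=\frac{Z_{n,d-1}}{Z_{n,d}},\qquad R_\ell=\frac{Z_{n-\ell,d}}{Z_{n,d}},\qquad P_\ell=\sum_{|\alpha|\le d}x^{\ell\alpha}.$$

\begin{lem}\label{basic}
Let $x\in(0,1]^r$.
\begin{enumerate}
\item[(i)] The ratio $\zeta=\zeta_{n,d}\le1$ increases with $n$ and decreases with $d$. We have $R_{\ell+\ell'}\le R_\ell R_{\ell'}$ and $(1-\ell^2/n)\zeta^\ell\le R_\ell\le\zeta^\ell$.
\item[(ii)] We have $n=\sum_{\ell\ge1}R_\ell P_\ell$ and $\frac12\min(n,P_1)\le\zeta P_1\le\min(n,P_1)$.
\item[(iii)] We have $1/\xi_{n,d}\le(h_d/h_{d-1})^n\le(1+r/d)^n$.
\end{enumerate}
\end{lem}

\begin{proof}
For positive variables $u_j$, the sequence $h_n(u)$ is a convolution of geometric sequences and so is log-concave. Hence $u_j\partial_j\log h_n(u)=\sum_{i\ge1}u_j^ih_{n-i}(u)/h_n(u)$ increases with $n$; that is, $h_n(u)/h_{n-1}(u)$ increases with each variable. Also $n!\,h_n(u)$ is log-convex, being the $n$th moment of $\sum u_jE_j$ for independent exponential variables $E_j$. This gives (i). The identity in (ii) is Newton's, and it yields $\zeta P_1\le n\le P_1\zeta/(1-\zeta)$.

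For (iii), expand $Z_{n,d}$ as a positive combination of products of at most $n$ of the $P_\ell$. By the monotonicity just proved, passing from $d-1$ to $d$ multiplies each $P_\ell$ by at most $h_d/h_{d-1}$. This ratio is at most its value at $x=(1,\dots,1)$.
\end{proof}

Write $q=x_1$ and $w=(x_2,\dots,x_r)$. Separating the vectors supported on the first coordinate gives
\begin{equation}\label{binary}
Z_{n,d}=\sum_{m=0}^n\binom{n+d-m}{d}_{\!q}h_m[Y_d],\qquad Y_d=\sum_{j=1}^d[d+1-j]\,h_j(w).
\end{equation}
Our first consequence concerns near-hook shapes (compare \cite{LR}).

\begin{prop}\label{hook}
If $\lambda_2\le1$ then $p_\lambda(a,b)=p_\lambda(b,a)$.
\end{prop}

\begin{proof}
Only the term $j=1$ of $Y_d$ contributes to the coefficient of $s_{(1^t)}(w)$ in \eqref{binary}. This coefficient is therefore $q^{\binom t2}\binom{n+d-t}{d}_q\binom dt_q$, which is symmetric in $n$ and $d$. Now $\langle H\rangle_{(\lambda_1,\tau)}$ is the coefficient of $q^{\lambda_1}s_\tau(w)$ in $H(1-q)\prod_{j\ge2}(1-x_j)(1-x_j/q)$. When $\tau$ is a column, this involves only the coefficients of columns in $H$.
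\end{proof}

\section{The algebra of semi-invariants}\label{s2}

\subsection{Multiplication by a linear form}
We regard $\Sym^iV\otimes\Sym^{d+1}V$ as the space of polynomials $g(l,F)$ which have degree $i$ in a linear form $l$ on $V$ and are linear in a form $F$ of degree $d+1$.

\begin{lem}\label{sl2}
The substitution $F=lF'$ defines a map $\Sym^iV\otimes\Sym^{d+1}V\to\Sym^{i+1}V\otimes\Sym^dV$ which is injective for $i\le d$ and surjective for $i\ge d$.
\end{lem}

\begin{proof}
Up to a scalar, it is the raising operator of $\mathfrak{sl}_2$ on $\Sym^{i+d+1}(V\oplus V)$, from weight $i-d-1$ to weight $i-d+1$.
\end{proof}

\begin{prop}\label{tail}
For $x\in(0,1]^r$ and $a\le j\le b$ we have $Z_{a,b}/Z_{b,a}\le e^{ra^2/j}Z_{a,j}/Z_{j,a}$.
\end{prop}

\begin{proof}
We first show that $Z_{n+1,a}h_n-Z_{n,a}h_{n+a}$ is a character. Let $\phi_F$ be a linear functional on forms of degree $n+a$, homogeneous of degree $n$ in a form $F$ of degree $a$. Suppose that $\phi_F(FG)=0$ for all $F$ and all $G$ of degree $n$. We must show that $\phi=0$.

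If not, put $F=l_1\cdots l_a+tH$ with the $l_i$ and $H$ generic, and let $\phi'$ be the lowest non-zero coefficient of $\phi_F$ as a polynomial in $t$. Then $\phi'(l_1\cdots l_aG)=0$, and $\phi'$ is homogeneous of degree at most $n$ in each $l_i$. By the injectivity in Lemma~\ref{sl2}, $\phi'(l_1\cdots l_{a-1}G')=0$ for all $G'$ of degree $n+1$. Removing the other $l_i$ in the same way gives $\phi'=0$, a contradiction.

Log-concavity and Lemma~\ref{basic}(iii) now give
$$\frac{Z_{n+1,a}}{Z_{n,a}}\ge\frac{h_{n+a}}{h_n}\ge\Big(\frac{h_{n+a+1}}{h_{n+a}}\Big)^a\ge\frac{Z_{a,n+a+1}}{Z_{a,n+a}}.$$
Hence $Z_{a,b}/Z_{b,a}\le Z_{a,b+a}/Z_{b,a}\le Z_{a,j+a}/Z_{j,a}$. Finally $Z_{a,j+a}\le e^{ra^2/j}Z_{a,j}$ by Lemma~\ref{basic}(iii).
\end{proof}

\subsection{Increasing one parameter}
Let $F_i$ be a generic form of degree $i$ on $W$. We let $c\in W^*$ act by $F_i\mapsto\sum_j\binom ijc^{i-j}F_j$. If we identify $(F_0,\dots,F_d)$ with the form $F(tv_0+u)=\sum_i\binom dit^{d-i}F_i(u)$ on $V$, this is the action of the unipotent radical $U$ of the stabiliser of $\mathbb Cv_0$.

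Let $T(n,d)$ be the space of $U$-invariant polynomials which are homogeneous of degree $n$ in the coefficients of $F_0,\dots,F_d$. The $\GL(W)$-module $S_\lambda W$ occurs in it $p_\lambda(n,d)$ times. By polarisation, $T(n,d)$ is also the space of symmetric, translation-invariant polynomials in $n$ points of $W^*$ having degree at most $d$ in each point.

We have $T(n,d)\subseteq T(n,d+1)$ and $F_0T(n,d)\subseteq T(n+1,d)$, so $p_\lambda(n,d)$ increases with both parameters. Moreover
$$D_\lambda(j)=p_\lambda(j,a)-p_\lambda(j-1,a)$$
is the multiplicity of $S_\lambda W$ in the restriction of $T(j,a)$ to the hyperplane $F_0=0$. Multiplying highest weight vectors on this hyperplane shows that
\begin{equation}\label{semigroup}
D_\beta(j')>0\quad\Longrightarrow\quad D_{\lambda+\beta}(j+j')\ge D_\lambda(j).
\end{equation}
We write $\nu\prec_j\lambda$ if $\lambda/\nu$ is a horizontal strip of size $j$.

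\begin{lem}\label{upper}
We have $p_\lambda(a,j)-p_\lambda(a,j-1)\le\sum_{\nu\prec_j\lambda}\overline p_\nu$.
\end{lem}

\begin{proof}
Taking the part of degree $j$ in the first point embeds $T(a,j)/T(a,j-1)$ in $\Sym^jW\otimes T(a-1,j)$. Now apply Pieri's rule.
\end{proof}

For a matching lower bound, let $\pi$ be the substitution $F_i\mapsto i\,lF_{i-1}$, where $l\in W^*$ is generic. It is $\GL(W)$-equivariant and sends $F_0$ to zero. Up to a scalar, it restricts a polynomial to those forms which have a linear factor vanishing at $v_0$.

\begin{lem}\label{lower}
Suppose that $m+d\le j$, $d<a$ and $2|\lambda|\le md$. Then $S_\lambda W$ occurs in $\pi T(j,a)$ at least $\sum_{\nu\prec_j\lambda}p_\nu(m,d)$ times.
\end{lem}

\begin{proof}
Apply Lemma~\ref{sl2} to $m$ tensor factors in turn and take $\mathfrak S_m$-invariants. This shows that $g(l,F)\mapsto g(l,lF')$ is a surjection of $\GL(V)$-modules
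$$\Sym^{j-m}V\otimes\Sym^m(\Sym^{d+1}V)\longrightarrow\Sym^jV\otimes\Sym^m(\Sym^dV).$$
It is therefore surjective on $U$-invariants. Given an invariant $g$, substitute for $l$ the linear form $tv_0+u\mapsto tF_0+F_1(u)$. We obtain an element of $T(j,d+1)\subseteq T(j,a)$. Its image under $\pi$ is a fixed non-zero multiple of $(F_0')^{j-m}g(l,lF')$, with $l(v_0)=0$. So it suffices to count the copies of $S_\lambda W$ among the $U$-invariants of the target which survive restriction to $l(v_0)=0$.

Let $\nu\prec_j\lambda$, and consider one of the $p_\nu(m,d)$ summands $S_{\nu_{[md]}}V$. As $\lambda_1\le md-|\nu|$, Pieri's rule provides a highest weight vector of weight $(md-|\nu|,\lambda)$ in $\Sym^jV\otimes S_{\nu_{[md]}}V$. Like any highest weight vector in such a tensor product, it has a non-zero coefficient on the highest weight vector of the second factor. This coefficient has degree zero in $v_0$, so it survives.
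\end{proof}

\subsection{Two families of highest weight vectors}
From now on $a\ge2r+2$. Part (ii) below uses positivity of even powers, an idea familiar from \cite{BCI}.

\begin{lem}\label{cov}
\begin{enumerate}
\item[(i)] Let $2\le k\le k'\le r$. There is a highest weight vector $K\in T(2k'-k+1,a)$, independent of $a$, which is non-zero on $F_0=0$ and satisfies $\pi K=0$. Its weight is $\beta=(1^k)+(1^{k'})+(c)$ for some $c\ge0$, and $c=0$ if $k=k'$.
\item[(ii)] If $1\le k\le r$ and $(r+2)^2\le j\le t\le a/2$, then $D_{((2t)^k)}(j)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $B$ be the symmetric matrix of the quadratic form $t^2F_0+2tF_1(u)+F_2(u)$ on $V$. The forms $C_i=\sum_j(-1)^j\binom{2i}jF_jF_{2i-j}$ on $W$ are $U$-invariant. Take columns $0,\dots,k$ of $B$, followed by the columns $(0,\nabla C_i(v_1))$ for $2\le i\le k'-k+1$. Let $K$ be the determinant formed by rows $0,\dots,k'$. The unipotent upper triangular group acts by unitriangular row and column operations, so $K$ is a highest weight vector of the stated degree and weight.

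The matrix $\pi B$ has rank at most $2<k+1$, so $\pi K=0$. Now take $F_1=u_1$, $F_2=u_2^2+\dots+u_k^2$ and $F_{2i-1}=u_1^{2i-2}u_{k+i-1}$ for the above values of $i$, with all other $F_j$ zero. The matrix is then a monomial matrix, so $K\ne0$ at this point of the hyperplane.

(ii) Let $\delta(y_0,\dots,y_k)$ be the determinant with columns $(1,y_i(v_1),\dots,y_i(v_k))$. For $1\le i\le a/2$, the power $\delta^{2i}\in T(k+1,a)$ is a highest weight vector of weight $((2i)^k)$. The product of $\delta^2$ over all $(k+1)$-subsets of $k+2$ points is a highest weight vector in $T(k+2,a)$ of weight $((2k+4)^k)$.

Each of these polynomials $g$ is non-negative at real points and vanishes when two points coincide. Suppose that $g$ were divisible by $F_0$. Then every monomial of $g$ would omit one of the points. Taking a difference in every point gives $g(y)=\sum_ig(y)|_{y_i=u}$ for all $u$. The summands are non-negative, hence bounded, hence constant in $u$. Putting $u$ equal to another point gives $g=0$, which is absurd.

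Finally write $j=j'(k+1)+j''(k+2)$ with $j'\ge1$ and $0\le j''\le k$. Split $t-j''(k+2)$ into $j'$ positive integers $i$, and apply \eqref{semigroup}.
\end{proof}

\begin{prop}\label{compare}
Let $K$ and $\beta$ be as in Lemma~\ref{cov}(i), and put $j_0=a+1-\deg K$. Suppose that $b>a$, that $\lambda-\beta$ is a partition, that $m+d\le j_0$ and that $2|\lambda|\le md$. Then
\begin{equation}\label{gain}
p_\lambda(b,a)-p_\lambda(a,b)\ \ge\sum_{\nu'\prec_{j_0}\lambda-\beta}p_{\nu'}(m,d)-\sum_{j>a}\sum_{\nu\prec_j\lambda}\big(\overline p_\nu-p_\nu(m,d)\big).
\end{equation}
\end{prop}

\begin{proof}
Compare both terms on the left with $p_\lambda(a,a)$, using Lemmas~\ref{upper} and~\ref{lower} for $a<j\le b$. For $j=a+1$ we also count the kernel of $\pi$ on the hyperplane. Multiplication by $K$ supplies $D_{\lambda-\beta}(j_0)$ independent highest weight vectors in this kernel, and Lemma~\ref{lower} bounds their number below by the first sum.
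\end{proof}

\section{Characters and random cycles}\label{s3}

In the rest of the paper all data belong to a sequence along which $a\to\infty$, and we pass to subsequences freely. Implied constants and the constants $c>0$ may depend on the sequence, and $c$ may change from line to line. We write $\poly$ for $a^{O(1)}$ and call a quantity \emph{tiny} if it is $O(\exp(-a^c))$. We assume in this section that
\begin{equation}\label{standing}
a^c\le n,d\le\poly,\qquad x\in(0,1]^r,\qquad\theta_1\le a^{-c}.
\end{equation}
We may suppose that each index $j$ is either \emph{light} ($x_j\to0$) or \emph{heavy} ($x_j\gg1$).

We have $Z_{n,d}=\sum\prod_\ell P_\ell^{c_\ell}/(\ell^{c_\ell}c_\ell!)$, summed over the cycle types $(c_\ell)$ of $\mathfrak S_n$. As in the theory of the ideal Bose gas, choose a cycle type with probability proportional to its term. Then give each $\ell$-cycle an independent label $\alpha$, with $|\alpha|\le d$, with probability $x^{\ell\alpha}/P_\ell$. Put
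$$X=\sum_{\text{cycles}}\ell\alpha,\qquad\sigma_j^2=\E\sum_{\text{cycles}}(\ell\alpha_j)^2,\qquad\tau_j=\E\sum_{\text{cycles}}(\ell\alpha_j)^4.$$
Then $\E e^{\ii\varphi\cdot X}=Z_{n,d}(xe^{\ii\varphi})/Z_{n,d}(x)$. We always take $\varphi\in[-\pi,\pi]^r$, and we write $|\sigma\varphi|^2=\sum\sigma_j^2\varphi_j^2$.

Let $\delta_j(\ell)=\min(d,1+1/(\ell\theta_j))$. The label of an $\ell$-cycle satisfies, for $1\le m\le4$,
\begin{equation}\label{one}
P_\ell\asymp\prod_j\delta_j(\ell),\qquad\E\alpha_j^m\asymp x_j^\ell\delta_j(\ell)^m,\qquad|\E e^{\ii\varphi\cdot\alpha}|\le\exp\big(-cx_j^\ell\min(\delta_j(\ell)^2\varphi_j^2,1)\big).
\end{equation}
Indeed, the simplex of labels lies between the cubes $[0,d/r]^r$ and $[0,d]^r$. These have comparable mass, and on each of them the coordinates are independent truncated geometric variables. In particular $s:=\min(n,P_1)\ge a^c$.

\begin{lem}\label{cycles}
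Assume \eqref{standing}.
\begin{enumerate}
\item[(i)] We have $\operatorname{Var}X_j\le\sigma_j^2$. If $j$ is light, then $\E X_j\asymp\sigma_j^2\asymp\tau_j\asymp sx_j$. If $j$ is heavy, then $\tau_j\le a^{-c}\sigma_j^4$ and $\sigma_j\ge a^c\min\big(1/\theta_j,\,d(1+n/P_1)\big)$.
\item[(ii)] Outside a set of cycle types of tiny probability, $c_1\asymp s$ and
$$|\E(e^{\ii\varphi\cdot X}\mid\text{cycle type})|\le e^{-c|\sigma\varphi|^2}+\text{tiny}.$$
\item[(iii)] If $x$ is ordered, and either $\theta_1d\ge1$ or $n\le2d$, then $\sigma_j^2\asymp sx_j\delta_j(1)^2$.
\item[(iv)] Suppose that all $\sigma_j\gg1$. If each $\theta_j$ moves by $O(1/\sigma_j)$ and stays non-negative, then each $\sigma_j$ changes by a bounded factor and $\E X_j$ changes by $O(\sigma_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
The number of $\ell$-cycles labelled $\alpha$ has mean $R_\ell x^{\ell\alpha}/\ell$. The second factorial moments of these numbers are $R_{\ell+\ell'}x^{\ell\alpha+\ell'\alpha'}/(\ell\ell')$. Since $R_{\ell+\ell'}\le R_\ell R_{\ell'}$, every function $f(\ell,\alpha)\ge0$ satisfies
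\begin{equation}\label{var}
\operatorname{Var}\sum_{\text{cycles}}f\le\E\sum_{\text{cycles}}f^2.
\end{equation}

\emph{Independent cycle counts.} Choose $z=e^{-\eta}<1$ with $\sum z^\ell P_\ell=n$. As in Lemma~\ref{basic}(ii), $zP_1\asymp s$ and $1/\eta\ge z/(1-z)\ge n/P_1$. Our model arises from independent Poisson variables $c_\ell$, of means $z^\ell P_\ell/\ell$, by conditioning on $\sum\ell c_\ell=n$. Before conditioning, this sum has mean $n$ and the log-concave law $\omega_m\propto z^mZ_{m,d}$.

Suppose that $\omega_m=e^\gamma\omega_n$ with $\gamma>0$, and say $m=n-k<n$. Then $\omega_{n-i}\ge\omega_n$ for $i\le k$, while $\omega_{n+i}\le e^{-\gamma i/k}\omega_n$. As the mean is $n$, we get $k^2/2\le k^2/\gamma^2$. The case $m>n$ is the same, so $\omega_m\ll\omega_n$ for all $m$. Hence $R_\ell\ll z^\ell$, and $\omega_n\gg1/n$ by Markov's inequality. Thus events of tiny probability remain so after conditioning. In particular $c_1\asymp s$ outside such an event.

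\emph{Light indices.} By \eqref{one},
\begin{equation}\label{moments}
\E\sum_{\text{cycles}}(\ell\alpha_j)^m\ll\sum_\ell\frac{z^\ell P_\ell}{\ell}x_j^\ell\big(\ell\delta_j(\ell)\big)^m.
\end{equation}
For light $j$ this is $O(sx_j)$. The $1$-cycles give the matching lower bounds. They also bound the conditional characteristic function by $\exp(-c\sigma_j^2\varphi_j^2)$.

\emph{Heavy indices.} Put
$$g(\ell)=\min(\ell d,1/\theta_j),\qquad\ell^*=\lceil1/(\eta+\theta_j)\rceil,\qquad J=g(\ell^*),\qquad v=\sum_{\ell\le\ell^*}\frac{zP_\ell}{\ell}g(\ell)^2.$$
We have $g(\ell)\le\ell\delta_j(\ell)\le(1+\ell\theta_j)g(\ell)$. For $\ell\le\ell^*$ we have $z^\ell\asymp z$ and $x_j^\ell\asymp1$. Since $P_\ell$ and $g(\ell)/\ell$ decrease, the terms of \eqref{moments} with $\ell>\ell^*$ contribute $O(zP_{\ell^*}J^m)$. Up to a constant, this is at most the contribution of $\ell^*/2\le\ell\le\ell^*$. So $\sigma_j^2\ll v$ and $\tau_j\ll J^2v$.

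Let $1\le\ell'\le\lceil J/d\rceil$, so that $\ell'\le\ell^*$. The Poisson number of cycles with length in $[\ell'/2,\ell']$ has mean $\gg zP_{\ell'}\ge a^c$. For $\ell'=1$ this holds because $s\ge a^c$. For $\ell'>1$ it holds because $z\gg1$ and $\ell'\theta_jd\ll1$, so that $P_{\ell'}\gg d$. Taking the largest $\ell'$ shows that $v\ge a^cJ^2$.

By Chernoff's bound, outside an event of tiny probability all these numbers of cycles exceed $a^c$, and $\sum_{\ell\le\ell^*}c_\ell g(\ell)^2\gg v$. Hence $\sigma_j^2\asymp v$. As $J\gg\min(1/\theta_j,d(1+1/\eta))$, this proves (i).

If $|\varphi_j|\le1/J$, then $\ell|\varphi_j|\le\pi$ for all $\ell\le\ell^*$, and \eqref{one} bounds the conditional characteristic function by $\exp(-cv\varphi_j^2)$. If $|\varphi_j|>1/J$, take $\ell'=\lceil1/(d|\varphi_j|)\rceil$. Each cycle with length in $[\ell'/2,\ell']$ then contributes a factor at most $e^{-c}$, so the product is tiny. Choosing the index $j$ with $\sigma_j|\varphi_j|$ largest proves (ii).

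(iii) Only heavy $j$ need attention. If $\theta_1d\ge1$, then $g(\ell)\asymp\delta_j(1)$ and $P_\ell\ll P_1/\ell$ for $\ell\le\ell^*$. If $\theta_1d<1$ and $n\le2d$, then $P_\ell\gg d/\ell$, which forces $\eta\gg1$ and $\ell^*\ll1$. In both cases $v$ is comparable to its first term.

(iv) Along the segment, each $x_j$ and $\delta_j(1)$ changes by a bounded factor. So \eqref{standing} persists, and (i) deals with light $j$. For heavy $j$, \eqref{var} gives
$$|\partial\sigma_j^2/\partial\theta_i|=\big|\operatorname{Cov}\big(X_i,\textstyle\sum(\ell\alpha_j)^2\big)\big|\le\sigma_i\tau_j^{1/2}\le a^{-c}\sigma_i\sigma_j^2.$$
By continuity, $\sigma_j$ changes by a factor $1+o(1)$. Finally $|\partial\E X_j/\partial\theta_i|\le\sigma_i\sigma_j$.
\end{proof}

\section{A local limit theorem for plethysm coefficients}\label{s4}

Let $a^c\le n,d\le\poly$ and $Z=Z_{n,d}$. Suppose that $\lambda$ has exactly $r$ parts, that $\lambda_1\ge a^c$, and that $\lambda_{[nd]}$ is a partition. Then $\lambda$ is interior to the Newton polytope of $Z$, so $Z(x)x^{-\lambda}$ has a unique minimum on the positive orthant. We call it the \emph{saddle point}. It is ordered, by symmetry, and it satisfies $\E X=\lambda$. Moreover
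\begin{equation}\label{saddle}
\min(n,d,1/\theta_1)^2\ll\lambda_1\ll P_1/\theta_1.
\end{equation}
The lower bound comes from the $1$-cycles, by Lemma~\ref{basic}(ii) and \eqref{one}. The upper bound comes from $\E X_1\le\sum\alpha_1/(e^{\theta\cdot\alpha}-1)\le\theta_1^{-1}\sum x^{\alpha/2}$. As $P_1\le(1+1/\theta_1)^r$, we see that \eqref{standing} holds. Also $\sigma_1\ge\dots\ge\sigma_r\ge1$.

Let $r'\ge1$ be the number of indices $j$ with $\sigma_j\to\infty$, the other $\sigma_j$ being bounded. We divide $\{0,\dots,r\}$ into \emph{blocks} as follows. For $j=1,\dots,r'$ in turn, if $(\theta_j-\theta_{j-1})\sigma_j$ is bounded, we lower $\theta_j$ to $\theta_{j-1}$ and put $j$ in the block of $j-1$. Otherwise we may suppose that this quantity tends to infinity, and $j$ starts a new block. Each $j>r'$ is a block by itself.

We call the resulting point $x$ the \emph{centre}, and work there for the rest of this section. The upper bound in \eqref{saddle} still holds, and $\E X_j=\lambda_j+O(\sigma_j)$ by Lemma~\ref{cycles}(iv). With $\sigma_0=\sigma_1$, both $x_j$ and $\sigma_j$ are constant on blocks. The \emph{window} is the set of $x'$ with $0\le\theta_j'-\theta_j\le1/\sigma_j$ for all $j$.

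We say that a Laurent polynomial $H$ is \emph{dominated} if $y_0^{nd}H(y_1/y_0,\dots,y_r/y_0)$ is invariant under permutations within blocks, and
$$|H(xe^{\ii\varphi})|\ll Z(x)\big(e^{-c|\sigma\varphi|^2}+\text{tiny}\big).$$
It is \emph{negligible} if, in addition, $H(xe^{\ii\varphi})=o(Z(x))$ uniformly for bounded $|\sigma\varphi|$. By Lemma~\ref{cycles}(ii), $Z$ is dominated.

\begin{thm}\label{llt}
There is a quantity $S\ge Z(x)x^{-\lambda}/\poly$ with the following properties.
\begin{enumerate}
\item[(i)] If $\mu-\lambda=O(1)$ and $\mu_{[nd]}$ is a partition, then $p_\mu(n,d)\gg Sx^{\lambda-\mu}$.
\item[(ii)] If $H$ is negligible, then $\langle H\rangle_\lambda=o(S)$.
\item[(iii)] If $H$ is dominated and has non-negative coefficients, and $H/Z\to\varrho$ uniformly on the window, then $\langle H\rangle_\lambda=\varrho\,p_\lambda(n,d)+o(S)$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $i\sim j$ if $i$ and $j$ lie in the same block. Products below run over $0\le i<j\le r$. Let $\chi_\lambda$ be the character of highest weight $\lambda_{[nd]}$ for the product of the unitary groups of the blocks. Put $y=xe^{\ii\varphi}$, with $\varphi_0=0$. Averaging Cauchy's formula over the permutations within blocks gives, for $H$ invariant as above,
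\begin{equation}\label{weyl}
\langle H\rangle_\lambda=Cx^{-\lambda}\int H(y)\,\chi_\lambda(e^{-\ii\varphi})\prod_{i\sim j}|e^{\ii\varphi_i}-e^{\ii\varphi_j}|^2\prod_{i\not\sim j}(1-y_j/y_i)\,d\varphi,
\end{equation}
where $C>0$ is a constant. We define
$$S=Z(x)x^{-\lambda}\chi_\lambda(1)\,(\sigma_1\cdots\sigma_r)^{-1}\prod_{i\sim j}\sigma_j^{-2}\prod_{i\not\sim j,\ j\le r'}(1-x_j/x_i).$$
In the last product $(\theta_j-\theta_i)\sigma_j\to\infty$. This gives the lower bound for $S$. On substituting $u_j=\sigma_j\varphi_j$, it also gives $1-y_j/y_i=(1-x_j/x_i)(1+o(|u|))$ for these pairs. The remaining factors $1-y_j/y_i$ are bounded. They tend to $1$ when $i\le r'<j$, because then $x_j/x_i\to0$ by Lemma~\ref{cycles}(i). As $|\chi_\lambda|\le\chi_\lambda(1)$, part (ii) follows by dominated convergence.

(iii) Normalised by $Z(x)$, the terms of $H(x)$ and of $Z(x)$ define two positive measures, in which the term $x^\nu$ sits at $((\nu_j-\lambda_j)/\sigma_j)_j$. The second measure is tight. Its Laplace transform is bounded on $[0,1]^r$ by Lemma~\ref{cycles}(iv), and the ratio of the two transforms tends to $\varrho$ there. By uniqueness of Laplace transforms, any vague limit of the first measure is $\varrho$ times the corresponding limit of the second. The total masses converge too, so the convergence is weak. Thus $H-\varrho Z$ is negligible, and (ii) applies.

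(i) We have $\chi_\mu(1)\asymp\chi_\lambda(1)$, and we shall only use that $\E X_j=\mu_j+O(\sigma_j)$. Apply \eqref{weyl} to the term of each cycle type separately. This expresses $p_\mu(n,d)/(Sx^{\lambda-\mu})$ as the expectation of a real quantity $I$ which depends on the cycle type. By Lemma~\ref{cycles}(ii), $|I|\ll1$ outside a set of tiny probability, and $|I|\le\poly$ always.

Fix $K$, and consider the non-exceptional cycle types for which each $X_j$ has conditional mean within $K\sigma_j$ of $\mu_j$ and conditional variance at most $K^2\sigma_j^2$. These have probability $1-O(K^{-2})$. For $j\le r'$ we have $\tau_j=o(\sigma_j^4)$. For $j>r'$, the expected number of cycles with $\ell\ge2$ and $\alpha_j>0$ is $O(sx_j^2)=o(1)$. After discarding probability $o(1)$, we may suppose that the conditional versions of these two estimates hold. It suffices to show that $I$ is bounded below by a positive constant on what remains, for each $K$. Indeed, one value of $K$ then gives a positive contribution, and larger values show that the negative contribution is arbitrarily small. So we take a sequence of such cycle types and show that $I$ has a positive limit along a subsequence.

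Conditionally, $X$ is a sum of independent vectors. Put $X_0=nd-\sum_{j\ge1}X_j$, and let $\bar\mu$ be obtained by averaging $\mu_{[nd]}$ over blocks. By Lyapunov's condition, $((X_j-\bar\mu_j)/\sigma_j)_{0\le j\le r'}$ converges to a Gaussian vector. It lies on the hyperplane with coefficients $\lim\sigma_j/\sigma_1$, and it is non-degenerate there by Lemma~\ref{cycles}(ii). The $X_j$ with $j>r'$ converge to independent Poisson variables, of means $t_j=\lim c_1x_j\in(0,\infty)$. As always for an infinitesimal triangular array, the Gaussian and Poisson limits are independent. By dominated convergence, $\lim I$ is a positive multiple of a product of two integrals.

In the Poisson integral, the factors $1-y_j/y_i$ extract the coefficient of the Schur function $s_{(\mu_{r'+1},\dots,\mu_r)}(t)$ in $\exp(\sum t_j)$. This is positive.

The Gaussian vector is invariant under permutations within blocks. It therefore splits into independent parts: its block averages, and a centred isotropic Gaussian on the sum-zero subspace of each block. The block averages contribute their density at zero, which is positive. On a block, let $\nu$ be the limit of $(\mu_{[nd]}-\bar\mu)/\sigma$, and let $\Delta$ be the Vandermonde product. By Weyl's formula, the normalised character tends to a constant multiple of $\det(e^{-\ii\nu_iu_j})/(\Delta(\nu)\Delta(u))$. This function is entire, and the limit equals $1$ at $\nu=0$. So the block contributes a constant multiple of
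$$\frac1{\Delta(\nu)}\int\Delta(u)e^{-\kappa|u|^2/2-\ii\nu\cdot u}\,du$$
for some $\kappa>0$. The integral is $e^{-|\nu|^2/2\kappa}$ times an alternating polynomial of degree at most $\deg\Delta$. Hence the contribution is $C'e^{-|\nu|^2/2\kappa}$, with $C'$ independent of $\nu$. At $\nu=0$ it equals $\int\Delta(u)^2e^{-\kappa|u|^2/2}du$, so $C'>0$.
\end{proof}

Let $\capa(\nu)$ be the infimum of $Z_\infty(x)x^{-\nu}$ over $x\in(0,1)^r$.

\begin{cor}\label{stable}
If $\nu$ has at most $r$ parts and $a^c\le|\nu|\le\poly$, then
$\capa(\nu)/\poly\le\overline p_\nu\le\vp(\nu)\le\capa(\nu)$.
\end{cor}

\begin{proof}
Only the first inequality needs proof. Reduce $r$ to the number of parts of $\nu$, and take $n=d=|\nu|^{r+1}$. At the saddle point, $1/\theta_1\ll|\nu|^{1/2}$ by \eqref{saddle}. A random vector partition with weights $x^\alpha$ therefore has expected size $O(\theta_1^{-r-1})=o(n)$. So $Z_{n,n}(x)\ge Z_\infty(x)/2$, and Theorem~\ref{llt}(i) applies.
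\end{proof}

\section{Partitions with a short second row}\label{s5}

\begin{thm}\label{short}
Suppose that $b>a$, that $\lambda$ has $r$ parts, that $\lambda_2\ge2$, and that $a<\lambda_1\le a^{2-c}$. Then $p_\lambda(a,b)\le p_\lambda(b,a)$ for large $a$, with strict inequality if $\lambda_1\ge2a$.
\end{thm}

We begin by choosing $K$ in Proposition~\ref{compare}. If $\lambda$ has two columns of the same height $k\ge2$, we take $k'=k$. Otherwise $\lambda_2<r$, and we let $k'$ and $k$ be the heights of the first two columns. In both cases $\lambda-\beta$ is a partition for large $a$.

\begin{lem}\label{near}
Let $\nu\prec_j\lambda$, with $j\ge a$ and $|\nu|\ge a/4$. Then there is $\nu'\prec_{j_0}\lambda-\beta$ with $\overline p_{\nu'}\ge\capa(\nu)/\poly$. If $j=a$, we can arrange that $\nu'-\nu=O(1)$.
\end{lem}

\begin{proof}
We have $(\lambda-\beta)_1\ge j_0$. Indeed, either $\beta_1=2<\deg K$, or $\lambda_1=|\nu|+j-O(1)$. Change $\nu$ by $O(1)$ so that it interlaces $\lambda-\beta$. Then adjust it one box at a time until the strip has size $j_0$. Altogether we remove $O(1)$ boxes from $\nu$, and we add $O(1)$ boxes if $j=a$. Adding a box to $\nu$ multiplies $\vp(\nu)$ by a factor between $1$ and $|\nu|+1$. Now use Corollary~\ref{stable}.
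\end{proof}

In a random vector partition with weights $x^\alpha$, the multiplicities of the parts are independent geometric variables. Let $N$ be any sum of independent geometric variables with ratios at most $e^{-\theta_1}$, where $\theta_1\le1$. Then $\log\E e^{u(N-\E N)}\ll u^2\E N/\theta_1$ for $|u|\le\theta_1/2$. So if $\E N\le a$ and $\epsilon>0$ is fixed,
\begin{equation}\label{conc}
\PP(|N-\E N|\ge\epsilon a)\le2e^{-c\theta_1a}.
\end{equation}

\subsection{Proof of Theorem~\ref{short} when $\lambda_1=O(a)$}
Take $m=d=\lfloor a/3\rfloor$. We claim that $1-p_\nu(m,m)/\overline p_\nu$ is tiny, uniformly over $\nu\subseteq\lambda$ with $\overline p_\nu\neq0$. It is zero if $|\nu|\le m$.

Otherwise, use as many variables as $\nu$ has parts, and let $x$ attain $\capa(\nu)$. The random vector partition has mean $\nu$, so $a^{-1/2}\ll\theta_1=o(1)$. For every $B$, its expected number of parts is at most $|\nu|/B+(B+1)^r/\theta_1$. This number is therefore $o(a)$. By \eqref{conc}, the probability of having more than $m$ parts is tiny, and so is the probability of a part of size greater than $m$. Thus $1-Z_{m,m}(x)/Z_\infty(x)$ is tiny. The claim follows from \eqref{crude} and Corollary~\ref{stable}.

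If all $\nu$ in the second sum of \eqref{gain} have $|\nu|\le m$, then that sum vanishes. Otherwise, as happens when $\lambda_1\ge2a$, choose among those with $|\nu|>m$ one for which $\overline p_\nu$ is largest. The second sum is a tiny multiple of $\overline p_\nu$. The first is at least $\overline p_\nu/\poly>0$, by Lemma~\ref{near} and the claim. \qed

\subsection{Proof of Theorem~\ref{short} when $\lambda_1/a\to\infty$}
Choose now $k$ with $\lambda_k-\lambda_{k+1}\ge\lambda_1/r$. For a small fixed $\epsilon>0$, put
$$t=\lfloor\epsilon a\rfloor,\qquad\mu=\lambda-((2t)^k),\qquad n=a+1-(r+2)^2.$$
Let $x$ be the saddle point of $\mu$ for $Z_{n,a}$. By \eqref{saddle}, $a^{c-1}\le\theta_1\le a^{-c}$. In particular $\poly=e^{o(\theta_1a)}$. We have
\begin{equation}\label{theta}
(e^{\ell\theta_i}-1)^{-1}\le(\theta_1/\theta_i)(e^{\ell\theta_1}-1)^{-1}.
\end{equation}
Together with \eqref{one}, this gives $\mu_k\ll(\theta_1/\theta_k)\mu_1$. So $\theta_k\ll\theta_1$, with a constant depending only on $r$, and we fix $\epsilon$ so that $x^{-\lambda}\le e^{\theta_1a/2}x^{-\mu}$. Now $Z_{a,b}\le Z_{a,a}\prod_{|\alpha|>a}(1-x^\alpha)^{-1}$ and $Z_{a,a}\le\poly\cdot Z_{n,a}$. By \eqref{crude},
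\begin{equation}\label{loss}
p_\lambda(a,b)-p_\lambda(a,a)\le\poly\cdot e^{-\theta_1a/2}Z_{n,a}(x)x^{-\mu}.
\end{equation}
Let $N$ be the number of parts of size at most $a$ in the random vector partition. As a function of $i$, $Z_{i,a}(x)$ is proportional to $\PP(N\le i)$.

\smallskip
\emph{Case 1: $\E N\ge a-t/2$.} Multiply the weights of all parts by a common factor at most $1$, so that $\E N=a-t/2$. This can only increase $\PP(N\le a-t)/\PP(N\le n)$. Hence $Z_{a-t,a}(x)/Z_{n,a}(x)$ is tiny, by \eqref{conc}. By Theorem~\ref{llt}(i) and \eqref{crude}, some $i$ with $a-t<i\le n$ has
$$D_\mu(i)\ge Z_{n,a}(x)x^{-\mu}/\poly.$$
Lemma~\ref{cov}(ii) and \eqref{semigroup} give $p_\lambda(b,a)-p_\lambda(a,a)\ge D_\lambda(a+1)\ge D_\mu(i)$. This exceeds \eqref{loss}.

\smallskip
\emph{Case 2: $\E N<a-t/2$.} Take $m=a-\lfloor t/4\rfloor$ and $d=\lfloor t/8\rfloor$ in \eqref{gain}. By \eqref{conc},
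\begin{equation}\label{defect}
Z_\infty(x)-Z_{m,d}(x)\le e^{-c\theta_1a}Z_\infty(x).
\end{equation}
By \eqref{crude}, the second sum in \eqref{gain} is therefore at most $e^{-(1+c)\theta_1a}Z_\infty(x)x^{-\lambda}$. It also follows from \eqref{defect} that the mean $\tilde\mu$ of the random vector partition differs from $\mu$ by a tiny amount.

Let $\nu\prec_a\lambda$ be obtained by deleting the bottom box of each of the last $a$ columns. Every row $i$ which loses a box has $\lambda_i>\lambda_1-a$. So $i\le k$, and $1\le\theta_i/\theta_1\le\tilde\mu_1/\tilde\mu_i\to1$ by \eqref{theta}. Thus $x^{-\nu}=e^{-(1+o(1))\theta_1a}x^{-\lambda}$. We claim that
\begin{equation}\label{cap}
\capa(\nu)\ge e^{-o(\theta_1a)}Z_\infty(x)x^{-\nu}.
\end{equation}
Granting this, take $\nu'=\nu+O(1)$ from Lemma~\ref{near}. Each $x_i\ge1/\poly$, because $\mu_i\ge1$. So \eqref{crude} and \eqref{defect} give
$$p_{\nu'}(m,d)\ge e^{-(1+o(1))\theta_1a}Z_\infty(x)x^{-\lambda},$$
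and the right side of \eqref{gain} is positive.

To prove \eqref{cap}, write $\Phi(\theta)=\log Z_\infty(x)$, $\Pi=\sum_{\alpha\in\NN^r}x^\alpha$ and $f(u)=\sqrt{1+u^2}-1$. The function $\Phi-\Pi$ is convex in $\theta$. Hence
$$\Phi(\theta+u)-\Phi(\theta)+\tilde\mu\cdot u\ \ge\ \Pi\,\E(e^{-u\cdot\alpha}-1+u\cdot\alpha)\ \gg\ \Pi\,\E f(u\cdot\alpha),$$
where $\alpha$ has independent geometric coordinates with ratios $x_i$. As $f$ is even and convex, resampling one coordinate gives $\E f(u\cdot\alpha)\ge\E f(u_i(\alpha_i-\alpha_i')/2)$. The last quantity is $\gg f(u_i/\theta_1)$ for $i\le k$, and is at least $f(u_i)/\poly$ for all $i$.

Now $\nu_i-\tilde\mu_i$ is $O(a)$ for $i\le k$ and tiny for $i>k$. By \eqref{saddle}, $\Pi\gg\theta_1\lambda_1$, so $\theta_1a=o(\Pi)$. Since $Af(u)-B|u|\ge-B^2/A$ for $0\le B\le A$, we obtain
$$\Phi(\theta+u)-\Phi(\theta)+\nu\cdot u\ge-O\big((\theta_1a)^2/\Pi\big)-o(1)=-o(\theta_1a)$$
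for all $u$. This is \eqref{cap}. \qed

\section{Partitions with a long second row}\label{s6}

\begin{thm}\label{long}
Suppose that $a<b\le\poly$, that $\lambda$ has $r$ parts, that $\lambda_{[ab]}$ is a partition, that $\lambda_2\ge2$, and that $\lambda_1\ge a^{2-o(1)}$. Then $p_\lambda(a,b)<p_\lambda(b,a)$ for large $a$.
\end{thm}

We apply Section~\ref{s4} to $Z=Z_{b,a}$. Unless we say otherwise, $x=(q,w)$ is the centre, and $P_1$, $s$, $\sigma_j$ and $S$ refer to $Z$. Put
\begin{equation}\label{Q}
Q=\frac{Z_{a,b}}{Z_{b,a}}=\prod_{j=a+1}^b\frac{\zeta_{j,a}}{\xi_{a,j}}.
\end{equation}
By \eqref{crude} and Theorem~\ref{llt}(i),
\begin{equation}\label{easy}
\text{the theorem holds if $Q(x)$ decays faster than every power of $a$.}
\end{equation}

\begin{lem}\label{dom}
Suppose that $Q(x)\le1$. Suppose also that $b\le2a$, or else that $P_1=O(a)$ and $\theta_1a\ge1$. If $H$ is one of $Z_{a,b}$, $Z_{b,a}-Z_{a,a}$ and $Z_{a,b}-Z_{a,a}$, then
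$$|H(xe^{\ii\varphi})|\le H(x)e^{-c|\sigma\varphi|^2}+\text{tiny}\cdot Z(x).$$
\end{lem}

\begin{proof}
Work in the cycle model for $(b,a)$ or $(a,b)$, as appropriate. Condition on the cycle type, and on which of the sets $\{0\}$, $\{1\le|\alpha|\le a\}$ and $\{|\alpha|>a\}$ contains each label. The labels remain independent, and $H$ is the generating function of an event determined by these data.

The hypotheses give $h_b\asymp h_a$ and $\min(a,h_b)\asymp s$. So, outside an event of tiny probability, there are $\gg s$ cycles of length one with labels in the middle set. These labels satisfy the last bound in \eqref{one}, as one sees by imposing $\alpha_1\ge1$ on the smaller cube. Lemma~\ref{cycles}(iii) finishes the proof.
\end{proof}

\subsection{The case $P_1/a\to\infty$}
By Lemma~\ref{basic}, $\zeta_{j,a}\le j/P_1$ and $1/\xi_{a,j}\le e^r$. So the factors of \eqref{Q} with $j\le2a$ tend to zero uniformly. If $b\le2a$, then $Z_{a,b}$ is negligible by Lemma~\ref{dom}, and Theorem~\ref{llt} applies. If $b>2a$, then Proposition~\ref{tail} with $j=2a$ gives $Q\le e^{-a}$, and \eqref{easy} applies.

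\medskip
From now on $P_1=O(a)$. Put
$$L=\theta_1a,\qquad M=\prod_{j\ge2}(1-x_j)^{-1},\qquad\psi(z)=\prod_{\gamma\in\NN^{r-1}}(1-zw^\gamma).$$
By \eqref{saddle} and \eqref{one}, $L\le a^{o(1)}$ and $M\ll1+L$. We shall use two identities, in which $R_i$ refers to the pair $(n,d)$:
\begin{align}
\xi_{n,d}&=\sum_i(-1)^ie_i[h_d(q,w)]\,R_i,\label{xi}\\
1-\zeta_{n,d}&=q^n\sum_ih_i\big[(h_d(1,w)-1)/q\big]\,R_i\,\xi_{n-i,d}.\label{zeta}
\end{align}
The first removes the vectors with $|\alpha|=d$. The second counts multisets of $n$ non-zero vectors, of which $i$ have $\alpha_1=0$.

\subsection{The case $x_2\gg1$, with $L$ bounded}
Here the comparison reduces to the following inequality.

\begin{lem}\label{schwarz}
Let $w\in[0,1)^{r-1}$ be non-zero, let $L\ge0$ and $u\ge1$, and put $\rho(z)=-z\psi'(z)/\psi(z)$. Define $y,\zeta\in(0,1)$ by
$$\int_0^u\rho(ye^{-Lt})\,dt=1,\qquad\int_0^1\rho(\zeta e^{-Lt})\,dt=u.$$
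Then $\zeta<\psi(ye^{-Lu})$.
\end{lem}

\begin{proof}
The function $\rho$ is increasing, with a simple pole at $1$, so $y$ and $\zeta$ are well defined. The map $\psi$ is a decreasing diffeomorphism of $[0,1]$ with $\psi''>0$. It is a limit of polynomials with real zeros, hence so is $\psi'$, and therefore $(\psi''/\psi')'\le0$. Thus the Schwarzian derivative $(\psi''/\psi')'-\frac12(\psi''/\psi')^2$ is negative. By the chain rule the same holds for $\Theta=\psi\circ\psi$, which means that $(\Theta')^{-1/2}$ is strictly convex. Moreover
$$\Theta'(0)=\Theta'(1)=\Big(1+\sum_{\gamma\ne0}w^\gamma\Big)\prod_{\gamma\ne0}(1-w^\gamma)<1.$$
So $\Theta'$ first increases and then decreases, and $\Theta$ has a unique fixed point $z_*$ in $(0,1)$, with $\Theta'(z_*)>1$. This must be the fixed point of $\psi$, whence $\rho(z_*)=|\psi'(z_*)|>1$.

Let $f(z)=\Theta(z)/z$. Then $f<1$ on $(0,z_*)$ and $f>1$ on $(z_*,1)$. The function $z\Theta'-\Theta$ vanishes at $0$, first increases and then decreases, and is positive at $z_*$. Hence $f'>0$ on $(0,z_*]$.

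Put $y_t=ye^{-Lt}$ and $\xi=\psi(y_u)$. Since $\rho(y_u)\le1/u\le1$, we have $y_u<z_*$. The substitution $t'=\int_t^u\rho(y_\tau)d\tau$ satisfies $\xi e^{-Lt'}=\psi(y_t)$, and so
$$\int_0^1\rho(\xi e^{-Lt'})\,dt'=\int_0^u\rho(\psi(y_t))\rho(y_t)\,dt=u+\int_0^u\frac{y_tf'(y_t)}{f(y_t)}\,dt.$$
If $L=0$, the last integrand is positive. If $L>0$, the last integral is $L^{-1}\log(f(y)/f(y_u))$, which is positive whether or not $y\le z_*$. Hence $\xi>\zeta$.
\end{proof}

We may suppose that $L$ and $w$ converge. In this subsection we use the same letters for their limits, which are the same throughout the window. Let $n/a$ and $d/a$ have finite positive limits $n'$ and $d'$. For the pair $(n,d)$,
$$P_\ell/a\to\sum_\gamma w^{\ell\gamma}\int_0^{d'}e^{-\ell Lt}dt.$$
Consider the identity $n=\sum R_\ell P_\ell$, together with Lemma~\ref{basic}(i). By Fatou's lemma, any limit $\zeta$ of $\zeta_{n,d}$ is less than $1$. Dominated convergence then gives $n'=\int_0^{d'}\rho(\zeta e^{-Lt})dt$. By \eqref{xi}, $\xi_{n,d}\to\psi(\zeta e^{-Ld'})$.

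Lemma~\ref{schwarz} now shows that, if $j/a\to u\in[1,\infty)$, then $\zeta_{j,a}/\xi_{a,j}$ tends to a limit less than $1$. So the factors of \eqref{Q} are at most $e^{-c}$ for $j\le2a$. For any fixed $K$, they are eventually at most $1$ for $j\le Ka$. If $b>Ka$, we use Proposition~\ref{tail} with $j=Ka$ and $K$ large. In all cases
$$Q\le\exp(-c\min(b-a,a)).$$
If $b>2a$, then \eqref{easy} applies. If $b\le2a$, we may suppose that $b-a$ is constant or tends to infinity. Then $Q$ tends to a limit $\varrho<1$ uniformly on the window. Lemma~\ref{dom} and Theorem~\ref{llt} give $p_\lambda(a,b)/p_\lambda(b,a)\to\varrho$.

\subsection{The case $x_2\gg1$, with $L\to\infty$}
By Lemma~\ref{cycles}(iii), across the window $\theta_1$ varies by at most $a^{-3/2+o(1)}$, and each $x_j$ by at most $a^{-1/2+o(1)}$. The following estimates are uniform on the window and for $a\le d\le b$.

We have $1-x_2\ge1/M=a^{-o(1)}$ and $\theta_1=a^{-1+o(1)}$. So $h_d(q,w)\sim q^dM\ll Le^{-L}\to0$, and \eqref{xi} gives, for all $n\ge1$,
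\begin{equation}\label{xi2}
-\log\xi_{n,d}\sim q^dM\zeta_{n,d}.
\end{equation}
Let $n\ge a$, so that $\zeta=\zeta_{n,d}\gg1$ by Lemma~\ref{basic}(ii). In \eqref{zeta} we have $\xi_{n-i,d}\sim1$ and $R_i=\zeta^i(1+O(i^2/n))$. With the weights $\zeta^ih_i[(h_d(1,w)-1)/q]$, the index $i$ is a sum of independent geometric variables and has second moment $M^{O(1)}=o(n)$. Therefore
\begin{equation}\label{zeta2}
1-\zeta_{n,d}\sim q^n\prod_{\gamma\ne0}(1-\zeta_{n,d}w^\gamma)^{-1},\qquad\text{that is,}\quad\psi(\zeta_{n,d})\sim q^n.
\end{equation}
Put
$$A=\log\frac{Z_{b,a}}{Z_{a,a}}=-\sum_{j=a+1}^b\log\zeta_{j,a},\qquad B=\log\frac{Z_{a,b}}{Z_{a,a}}=-\sum_{j=a+1}^b\log\xi_{a,j},$$
and let $y=\zeta_{a,a}(M-1)\gg1$. Recall that $\zeta_{a,j}\le\zeta_{a,a}\le\zeta_{j,a}$. Up to factors $1+o(1)$, the $j$th term of $A$ is at least $q^je^y$, and the $j$th term of $B$ is at most $q^j(1+y)$. Hence
$$\exp(-a^{o(1)})\le B\le(1-c)A.$$
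If $A(x)\to\infty$, then $Z_{a,b}$ is negligible by Lemma~\ref{dom}, and we are done.

Suppose that $A(x)$ is bounded. We claim that $A$ and $B$ vary by factors $1+o(1)$ on the window. By \eqref{xi2} and \eqref{zeta2}, their terms with $j>a^{5/4}$ have tiny sum. For $j\le a^{5/4}$, the power $q^j$ varies by a factor $1+o(1)$. So do $M$ and $\psi(z)$, uniformly for $z\in[0,1)$. Since $\psi(z)/(1-z)$ is decreasing, \eqref{zeta2} shows that the same is true of $1-\zeta_{j,a}$ and $1-\zeta_{a,j}$. As $\zeta_{j,a}$ and $\zeta_{a,j}$ are bounded away from zero, the claim follows.

Now consider $H_1=(Z_{b,a}-Z_{a,a})/A(x)$ and $H_2=(Z_{a,b}-Z_{a,a})/A(x)$. The index $0$ is a block by itself, since $\theta_1>0$. So both are dominated, by Lemma~\ref{dom}. By the claim we may suppose that $H_i/Z\to\varrho_i$ on the window, and
$$\varrho_1-\varrho_2=\lim(1-e^{B-A})/A>0.$$
Theorem~\ref{llt} gives $\langle H_1-H_2\rangle_\lambda>0$, as required.

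\subsection{The case $x_2\to0$}
Here Hermite reciprocity forces cancellation, and we need an expansion with a relative error. We have $s\asymp[a]=a^{1-o(1)}$, and $\sigma_j^2\asymp[a]x_j\asymp\lambda_j$ for $j\ge2$. By Lemma~\ref{cycles}(i), $\sigma_1\ge a^c[b]$ in the models for both $(b,a)$ and $(a,b)$. So we can choose $c_0>0$ such that, off the \emph{major arc} $|\varphi_1|\le a^{-c_0}/[b]$, both characteristic functions are tiny.

On the major arc, replacing $q$ by $y_1=qe^{\ii\varphi_1}$ changes $q^a$, and each $[m]$ with $m\le2b$, by a factor $1+o(1)$. Put
$$\kappa(q)=\frac{q^a[b-a][a-1][b-1]}{[a+b][a+b-1]}\asymp\frac{q^a[b-a][a]}{[b]}.$$

\begin{lem}\label{analytic}
There is an $\epsilon>0$ with the following property. For $y_1$ on the major arc and complex $y'=(y_2,\dots,y_r)$ with $|y'|\le\epsilon$, we have $Z_{b,a}(y)=e^{G(y)}Z_{a,b}(y)$, where
$$G(y)=\kappa(y_1)h_2(y')+O(\kappa(q)|y'|^3).$$
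\end{lem}

\begin{proof}
\emph{Non-vanishing.} Removing the vectors with $\alpha_1=0$ gives the polynomial identity $q^nZ_{n,d-1}=\sum_i(-1)^ie_i[h_d(1,w)]Z_{n-i,d}$. Eliminating $Z_{n,d-1}$ by means of \eqref{xi}, we obtain
$$\sum_\Gamma(-1)^{|\Gamma|}\Big[n+\sum_{\gamma\in\Gamma}(d-|\gamma|)\Big]Z_{n-|\Gamma|,d}\prod_{\gamma\in\Gamma}w^\gamma=0,$$
where $\Gamma$ runs over the sets of vectors $\gamma\in\NN^{r-1}$ with $|\gamma|\le d$. Evaluate this at $y$, for $n+d\le a+b$. The sets $\varnothing$ and $\{0\}$ contribute $[n]Z_{n,d}-[n+d]Z_{n-1,d}$. For the other sets, the bracket is $O(|\Gamma|)$ times $|[n+d]|$, and $\sum_\Gamma|\Gamma|2^{|\Gamma|}\prod|y'^\gamma|=O(\epsilon)$. By induction on $n$ we find that $Z_{n,d}(y)\ne0$, that $|\zeta_{n,d}(y)|\le2$, and that
\begin{equation}\label{rec}
\zeta_{n,d}(y)=\frac{[n]}{[n+d]}(1+O(\epsilon)),
\end{equation}
with the brackets evaluated at $y_1$. So $G$ can be defined as an analytic function of $y'$ which vanishes at $y'=0$.

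\emph{The size of $G$.} By \eqref{xi} and \eqref{rec}, $\xi_{n,d}(y)=[d]/[n+d]+O(\epsilon q^d)=1+O(q^d)$. Then \eqref{zeta} gives $\zeta_{j,a}(y)=1+O(q^j)$. For $j\ge a$ we also have $|\xi_{a,j}(y)|\ge1/3$. By \eqref{Q},
$$-\operatorname{Re}G\ll\sum_{j=a+1}^bq^j\le q^a[b-a].$$
If $[b]\ll[a]$, the Borel--Carath\'eodory inequality gives $G=O(\kappa(q))$ for $|y'|\le\epsilon/2$.

If instead $[b]/[a]\to\infty$, then $q^a\to1$ and $b/a\to\infty$, so $\kappa(q)\asymp a$. Let $\Psi_{n,d}=Z_{n,d}(y)/Z_{n,d}(y_1,0)$. Then $|\Psi_{a,b}|\le e^{O(a)}$ by \eqref{rec}. Also $|\Psi_{b,a}|\le e^{O(a)}$ by \eqref{binary}, in which the $m$th binomial coefficient has modulus at most $2^m$ times that of the first. Applying the same inequality to both logarithms, we again get $G=O(\kappa(q))$.

\emph{The Taylor expansion.} By Cauchy's estimates it remains to compute $G$ to second order. By \eqref{binary}, the terms of $\Psi_{n,d}$ in $1$, $h_1(y')$ and $e_2(y')$ are symmetric in $n$ and $d$. The coefficient of $h_2(y')$ is
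$$\frac{[n][d-1]}{[n+d]}+\frac{[n][n-1][d][d+1]}{[2][n+d][n+d-1]}.$$
The difference between its values at $(b,a)$ and $(a,b)$ is $\kappa$, by the identities
\begin{gather*}
[b][a-1]-[a][b-1]=-q^{a-1}[b-a],\qquad[a][b]-[a+b-1]=q[a-1][b-1],\\
[b-1][a+1]-[a-1][b+1]=[2]q^{a-1}[b-a].
\end{gather*}
Shrinking $\epsilon$ completes the proof.
\end{proof}

Put $g=\kappa(q)h_2(w)\asymp\kappa(q)x_2^2$, so that $g\ge\exp(-a^{o(1)})$. For $y=xe^{\ii\varphi}$ on the major arc, the lemma gives
$$G(y)=g\,(\Lambda(y)+o(1)),\qquad\Lambda(y)=\frac{q\,h_2(y')}{y_1h_2(w)},\qquad|\Lambda|\le1.$$
In particular $Q(x)=e^{-(1+o(1))g}\le1$. By \eqref{easy} we may suppose that $g\le\log^2a$.

Suppose first that $g\gg1$. Since $\kappa(q)x_2x_j=o(\sigma_j^2)$ for $j\ge2$, we have on the major arc
$$\operatorname{Re}G\ge g/2-O\Big(\kappa(q)x_2\sum_{j\ge2}x_j\varphi_j^2\Big)\ge g/2-o(|\sigma\varphi|^2),\qquad|G|\le2\log^2a.$$
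So $Z_{a,b}$ is dominated, and it is negligible if $g\to\infty$. If $g$ is bounded, note that $\sigma_2^2\gg g/x_2\to\infty$. For bounded $|\sigma\varphi|$ we then have $\Lambda=1+O(1/\sigma_2)+o(1)$, and so $G=g+o(1)$. In either case $Z_{a,b}-e^{-g}Z$ is negligible, and Theorem~\ref{llt} gives the result.

Suppose finally that $g\to0$. The indices $1$ and $2$ lie in different blocks, so $h_2(y')/(y_0y_1)$ is invariant under permutations within blocks. Hence $(Z-Z_{a,b})/g-\Lambda Z$ is negligible. Write $\lambda=(\lambda_1,\tau)$. By Theorem~\ref{llt}(ii) and Pieri's rule,
$$\frac{p_\lambda(b,a)-p_\lambda(a,b)}g=\frac q{h_2(w)}\sum_{\tau'\prec_2\tau}p_{(\lambda_1+1,\tau')}(b,a)+o(S).$$
As $\tau_1=\lambda_2\ge2$, we can obtain one $\tau'$ by deleting the bottom box of each of the last two columns of $\tau$. These boxes lie in rows of $\lambda$ with $\lambda_j\asymp\lambda_2$, and hence $x_j\asymp x_2$. By Theorem~\ref{llt}(i), this term contributes $\gg S$. The other terms are non-negative. This completes the proof of Theorem~\ref{long}. \qed

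\section{Consequences for Foulkes' conjecture}\label{s7}

\begin{proof}[Proof of Theorems A and B]
If $\lambda_2\le1$, then equality holds in \eqref{F} by Proposition~\ref{hook}. If $\lambda_1\le a$, then $\lambda$ has no horizontal strip of size greater than $a$, so Lemma~\ref{upper} gives $p_\lambda(a,b)=p_\lambda(a,a)\le p_\lambda(b,a)$. By \cite{O2}, the Foulkes--Howe map $\Sym^b(\Sym^aV)\to\Sym^a(\Sym^bV)$ is surjective for every $V$ whenever $a\ge2$ and $b\ge a(a-1)$. So \eqref{F} holds for $b>a^2$.

Suppose that no $a_0(r)$ as in the two theorems exists. Then there is a sequence of counterexamples $(a,b,\lambda)$ with $a\to\infty$, $a<b\le a^2$, $\lambda_1>a$ and $\lambda_2\ge2$, in which $\lambda_{[ab]}$ is a partition. Pass to a subsequence along which the number of parts of $\lambda$ is constant and $\log\lambda_1/\log a$ converges. If the limit is less than $2$, we contradict Theorem~\ref{short}. Otherwise we contradict Theorem~\ref{long}.

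Finally, let $\dim V=r+1$. By complete reducibility, the injection in Theorem A exists precisely when \eqref{F} holds for all $\lambda$ with at most $r$ parts. Any exception has $a<a_0(r)$ and $b\le a^2$, and there are only finitely many such pairs.
\end{proof}

By Schur--Weyl duality, we can restate the result for symmetric groups.

\begin{cor}
There is a function $k(a)\to\infty$ with the following property. For all $b\ge a$, every Specht module labelled by a partition of $ab$ with at most $k(a)$ rows occurs in $\operatorname{ind}_{\mathfrak S_a\wr\mathfrak S_b}^{\mathfrak S_{ab}}\mathbb C$ at least as often as in $\operatorname{ind}_{\mathfrak S_b\wr\mathfrak S_a}^{\mathfrak S_{ab}}\mathbb C$.
\end{cor}

\begin{proof}
Put $a_0(0)=1$, and let $k(a)-1$ be the largest $r\le a$ with $a_0(r)\le a$.
\end{proof}

\end{document}
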